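\documentclass{article}
\usepackage{amsthm,amsmath,amssymb,geometry,hyperref}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{definition}[theo]{Definition}
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{corollary}[theo]{Corollary}
\newtheorem{conjecture}[theo]{Conjecture}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\title{Strong Property (T) and rank one CAT(0) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{0.8\textwidth}
\textsc{Abstract.} We construct a group which acts freely and cocompactly on a $4$-dimensional CAT(0) complex, contains a rank one isometry, and has Lafforgue's strong Property $(T)$ with respect to all Banach spaces of nontrivial type. This disproves, already among CAT(0) groups, the conjecture that groups with strong Property $(T)$ act elementarily on hyperbolic spaces.

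The main tool is a Mautner phenomenon for thin subgroups, valid for representations of small exponential growth. Moreover, the quotient complex can be chosen to contain any given finite nonpositively curved Euclidean complex as a locally convex subspace.
\end{minipage}
\end{center}

\section{Introduction}

A countable group has Kazhdan's \emph{Property $(T)$} when all its affine isometric actions on Hilbert spaces fix a point \cite{BHV}. Higher rank lattices have this property, but so do many hyperbolic groups. Property $(T)$ therefore does not separate higher rank from negative curvature.

Lafforgue's \emph{strong Property $(T)$} \cite{La08} extends this rigidity to representations whose norm grows at a small exponential rate. It arose as an obstacle to the known approaches to the Baum--Connes conjecture, and it became a tool in the work of Brown, Fisher and Hurtado on Zimmer's conjecture \cite{BFH}. Unlike Property $(T)$, it seemed to separate the two geometries. It holds for higher rank simple groups and their lattices \cite{La08,dlS}, and for cocompact lattices of $\tilde A_2$-buildings \cite{LSW}. In negative curvature there is the following obstruction, due to Lafforgue for graphs of bounded degree and to Lajoinie-Dodel in general.

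\begin{theo}[{\cite[Theorem 1.4]{La08}, \cite[Theorem 1.3]{LD}}]\label{thm:fine}
A group with strong Property $(T)$ has bounded orbits whenever it acts isometrically on a uniformly fine hyperbolic graph.
\end{theo}

In particular, such a group is not hyperbolic relative to subgroups of infinite index. For higher rank lattices, actions on hyperbolic spaces are elementary without any finiteness assumption on the space \cite{Ha}. This led Lajoinie-Dodel to the following conjecture.

\begin{conjecture}[{\cite[Conjecture 1.2]{LD}}]\label{conj}
A countable group with strong Property $(T)$ has no non-elementary isometric action on a Gromov-hyperbolic space.
\end{conjecture}

CAT(0) groups are a natural test, since rank has a geometric meaning for them. An isometry of a proper CAT(0) space has \emph{rank one} if it translates a geodesic line which bounds no flat half-plane. The rank rigidity conjecture \cite{BB} predicts that a geodesically complete CAT(0) space with a geometric action and no rank one element is a product, a higher rank symmetric space or a higher rank Euclidean building. Conjecture \ref{conj} implies that a CAT(0) group with strong Property $(T)$ has no rank one element, so that strong Property $(T)$ would detect higher rank.

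In this article we show that it does not. This remains true for \emph{strong Banach Property $(T)$}, in which Hilbert spaces are replaced by all Banach spaces of nontrivial type.

\begin{theo}\label{thm:main}
Let $Z$ be a finite connected piecewise Euclidean complex of nonpositive curvature. Then $Z$ is a locally convex subspace of a finite connected piecewise Euclidean complex $W$ of nonpositive curvature, of dimension $\max(4,\dim Z)$, such that the group $G=\pi_1(W)$
\begin{itemize}
\item has strong Banach Property $(T)$, and
\item contains a rank one isometry of the universal cover of $W$.
\end{itemize}
\end{theo}

A group acting properly on a proper CAT(0) space with a rank one element is virtually cyclic or acylindrically hyperbolic \cite{BF,Si,Os}. An infinite group with Property $(T)$ is not virtually cyclic. Taking for $Z$ a point, we obtain the following.

\begin{corollary}
Conjecture \ref{conj} is false. There is an acylindrically hyperbolic group with strong Property $(T)$ which acts freely and cocompactly on a $4$-dimensional CAT(0) complex.
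\end{corollary}

Thus the obstruction for relatively hyperbolic groups does not extend to rank one CAT(0) groups. Proposition \ref{prop:fixed} below gives a second consequence.

\begin{corollary}\label{cor:fixed}
There is a rank one CAT(0) group which fixes a point in each of its affine isometric actions on a Banach space of nontrivial type. This covers all uniformly convex spaces, and in particular $L^p$ for $1<p<\infty$.
\end{corollary}

To prove Theorem \ref{thm:main}, we glue together many copies of a compact quotient of a product of two buildings. The resulting group is generated by copies of an irreducible lattice. The following theorem allows invariance to pass from each copy to the next. Call an element of $\SL_3(\Q_p)$ \emph{regular} if its eigenvalues have three distinct absolute values. We write $|\cdot|$ for word length.

\begin{theo}\label{thm:mautner}
Let $\Gamma$ be a finitely generated dense subgroup of $\SL_3(\Q_p)$ such that the discrete group $K=\Gamma\cap\SL_3(\Z_p)$ has Property $(T)$. Let $F\le\Gamma$ be a Zariski dense subgroup containing a regular element, and let $\cE$ be a class of Banach spaces of nontrivial type.

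There is $s>0$ with the following property. Let $\pi$ be a representation of $\Gamma$ on a space $E\in\cE$ with $\sup_\gamma e^{-s|\gamma|}\|\pi(\gamma)\|<\infty$. If $\xi\in E$ is $K$-invariant and $\eta\in E^*$ is $F$-invariant, then
$$\eta(\pi(\gamma)\xi)=\eta(\xi)\qquad\text{for all }\gamma\in\Gamma.$$
\end{theo}

In our application $F$ is a free group of rank two. For unitary representations, Theorem \ref{thm:mautner} is a standard consequence of the Howe--Moore theorem \cite{HM}. One extends part of the representation to the closure of $\Gamma$, a familiar step in the rigidity theory of irreducible lattices \cite{Ma,Sh}. That argument needs the representation to be bounded. We replace it with an average over exponentially many elements of $F$. To estimate the average we apply an inequality of Bourgain \cite{Bo} once at each $p$-adic scale, an idea which Lafforgue introduced in \cite{La09}.

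The closest earlier work we know is that of Minasyan and Osin \cite{MO}. They construct an acylindrically hyperbolic group with the fixed point property on all $L^p$-spaces, as a common quotient of all non-elementary hyperbolic groups. Dru\c tu and Mackay \cite{DM} observed, using work of de Laat and de la Salle, that this group also has fixed points for uniformly Lipschitz affine actions on uniformly curved spaces. These results concern uniformly bounded representations. The construction imposes infinitely many relations and does not provide a geometric action on a CAT(0) space. Caprace's Kac--Moody example, described in \cite{CK}, is a finitely presented Kazhdan group which is normally generated by $\SL_3(\Z)$ and acts non-elementarily on a hyperbolic space; strong Property $(T)$ is not asserted for it. In contrast with Corollary \ref{cor:fixed}, infinite hyperbolic groups and groups hyperbolic relative to subgroups of infinite index have unbounded actions on $\ell^p$ for large $p$ \cite{Yu,CD}.

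Our complexes are not manifolds. We do not decide whether the fundamental group of a closed rank one manifold of nonpositive curvature can have strong Property $(T)$.\\

\textbf{Structure of the article.} Section \ref{sec:T} recalls strong Property $(T)$ and the inequality of Bourgain. Section \ref{sec:buildings} describes the lattice and the geodesic loops used in the construction. In Section \ref{sec:complex} we build $W$ and prove the geometric assertions of Theorem \ref{thm:main}. Section \ref{sec:unitary} explains the rigidity of $G$ in the simplest case, that of unitary representations. In Section \ref{sec:proof} we prove Theorem \ref{thm:mautner} and complete the proof of Theorem \ref{thm:main}.

\section{Strong Property $(T)$}\label{sec:T}

\subsection{Definition and fixed point properties}

Banach spaces are complex; real spaces are treated by complexification. A class $\cE$ of Banach spaces has \emph{nontrivial type} if there are $q>1$ and $C$ such that
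$$\mathbb E\Big\|\sum_i\epsilon_iv_i\Big\|\le C\Big(\sum_i\|v_i\|^q\Big)^{1/q}$$
for all finite families $(v_i)$ in a space of $\cE$, where the $\epsilon_i$ are independent uniform signs. Hilbert spaces form such a class. If $\cE$ has nontrivial type, so do the class of duals of its members and the class of subspaces of $\ell^2$-sums of its members, see \cite{Mau}.

A representation $\pi$ of a finitely generated group is \emph{$(s,L)$-bounded} if $\|\pi(g)\|\le Le^{s|g|}$ for all $g$. We use strong Property $(T)$ in the following form.

\begin{definition}\label{def:T}
A finitely generated group $G$ has \emph{strong Property $(T)$ with respect to $\cE$} if there are $s>0$ and finitely supported probability measures $m_n$ on $G$ such that the following holds. For every $L$ and every $(s,L)$-bounded representation $\pi$ on a space of $\cE$, the operators $\pi(m_n)$ converge in norm to an operator $P_G$ satisfying
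$$\pi(g)P_G=P_G\pi(g)=P_G\qquad(g\in G),$$
and the convergence is uniform in $\pi$ for fixed $L$.

The group has \emph{strong Banach Property $(T)$} if this holds for every class of nontrivial type.
\end{definition}

The operator $P_G$ is a projection onto the invariant vectors. Word length dominates every length function up to constants, and uniform convergence means that $m_n$ converges in Lafforgue's Banach algebras. So Definition \ref{def:T} implies the original definitions of \cite{La08,La09}. The next statement is due to Lafforgue \cite{La09}.

\begin{proposition}\label{prop:fixed}
If $G$ has strong Banach Property $(T)$, every affine isometric action of $G$ on a space $E$ of nontrivial type has a fixed point.
\end{proposition}

\begin{proof}
The action is the restriction to $E\times\{1\}$ of a linear representation on $E\oplus\mathbb C$ whose norm grows at most linearly. Each $\pi(m_n)$ preserves $E\times\{1\}$, hence so does $P_G$. Thus $P_G(0,1)$ is a fixed point.
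\end{proof}

\subsection{Examples}

We only need the following examples.

\begin{theo}[\cite{La09,dlS}]\label{thm:lattices}
A cocompact lattice in a finite product of groups $\SL_3(\Q_p)$ has strong Banach Property $(T)$.
\end{theo}

The form given in Definition \ref{def:T} is contained in de la Salle's property $(*_{\cE})$. See \cite[Theorem 1.4]{dlS}, together with the stability of $(*_{\cE})$ under direct products and passage to lattices in higher rank groups, proved in the same article.

\subsection{Eigenvectors in spaces of nontrivial type}

In a Hilbert space the following lemma holds with $m=4$, by orthogonality.

\begin{lem}\label{lem:fourier}
For each class $\cE$ of nontrivial type there is an integer $m\ge2$ with the following property. Let $B$ be a subspace of a finite $\ell^2$-sum of copies of a space of $\cE$, and let a finite group $A$ act on $B$ by linear isometries. Let $\psi_1,\dots,\psi_m:A\to\mathbb C^\times$ be distinct homomorphisms, and let $v_i\in B$ satisfy $a\cdot v_i=\psi_i(a)v_i$ for all $a\in A$. Then
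$$\Big\|\frac1m\sum_{i=1}^mv_i\Big\|\le\frac12\max_i\|v_i\|.$$
\end{lem}

\begin{proof}
The spaces $B$ form a class of nontrivial type. By Bourgain's theorem \cite{Bo}, there are $q>1$ and $C$ such that
$$\Big(\frac1{|A|}\sum_{a\in A}\Big\|\sum_i\psi_i(a)v_i\Big\|^2\Big)^{1/2}\le C\Big(\sum_i\|v_i\|^q\Big)^{1/q}$$
for arbitrary vectors $v_i\in B$ and distinct characters $\psi_i$ of an arbitrary finite abelian group $A$. The constants can be taken uniform over the class: apply the theorem to an $\ell^2$-sum of its finite-dimensional members.

Our characters factor through the abelianization of $A$, and the left-hand side equals $\|\sum v_i\|$ because the action is isometric. Take $m$ with $Cm^{1/q-1}\le1/2$.
\end{proof}

\section{Products of buildings and geodesic loops}\label{sec:buildings}

Fix an integer $k\ge2$ and two distinct primes $p_0,p_1\ge4k$ congruent to $1$ modulo $4$. The index $\eps$ ranges over $\{0,1\}$.

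\subsection{An irreducible lattice}

Let $\mathbf G$ be the special unitary group over $\Q$ of the form $|z_1|^2+|z_2|^2+|z_3|^2$ on $\Q(\sqrt{-1})^3$. The group $\mathbf G(\mathbb R)$ is compact, and $\mathbf G$ is isomorphic to $\SL_3$ over $\Z_p$ when $p\equiv1\pmod 4$. Put $H_\eps=\mathbf G(\Q_{p_\eps})=\SL_3(\Q_{p_\eps})$. Let $\Gamma$ be the principal congruence subgroup of level $9$ in $\mathbf G(\Z[1/p_0p_1])$.

We use the following standard facts \cite{PR,Ma}. The group $\Gamma$ is a cocompact lattice in $H_0\times H_1$. By strong approximation it embeds densely in each $H_\eps$, it maps onto $\SL_3(\F_5)$ by reduction modulo $5$, and it is a proper subgroup of the congruence subgroup of level $3$. The latter is torsion-free. Every finite index subgroup of $\Gamma$ is also dense in $H_\eps$, because $H_\eps$ has no proper subgroup of finite index.

Let $X_\eps$ be the Bruhat--Tits building of $H_\eps$, made of equilateral triangles of side $1$. Let $x_\eps$ be the vertex fixed by $\SL_3(\Z_{p_\eps})$. Set
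$$X=X_0\times X_1,\qquad x=(x_0,x_1),\qquad M=\Gamma\backslash X,$$
and let $o\in M$ be the image of $x$. Then $M$ is a finite nonpositively curved complex of dimension $4$, and $\pi_1(M,o)=\Gamma$.

Let $S\subset M$ be the image of the orbit $(H_0\times H_1)x$. The congruence subgroup of level $3$ acts freely on this orbit, so $S$ has at least two points. Fix $o'\in S\setminus\{o\}$.

Let $N_0$ and $N_1$ be the images in $M$ of $X_0\times\{x_1\}$ and $\{x_0\}\times X_1$. By density, their preimages in $X$ are $X_0\times H_1x_1$ and $H_0x_0\times X_1$. Hence $N_0$ and $N_1$ are connected, locally convex subcomplexes, and both contain $S$. At a point of $S$, the link in $M$ is the spherical join of the links in $N_0$ and $N_1$. Their fundamental groups at $o$ are
$$K_0=\Gamma\cap\big(H_0\times\SL_3(\Z_{p_1})\big),\qquad K_1=\Gamma\cap\big(\SL_3(\Z_{p_0})\times H_1\big).$$
The group $K_\eps$ is a cocompact lattice in $H_\eps$. So Theorem \ref{thm:lattices} applies to $\Gamma$, $K_0$ and $K_1$.

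\subsection{Diagonal segments}

The link of $x_\eps$ is the incidence graph of the projective plane over $\F_{p_\eps}$, with edges of length $\pi/3$. Its edges are the flags, and $\SL_3(\Z_{p_\eps})$ permutes them transitively.

Let $a_\eps=\mathrm{diag}(p_\eps,1,p_\eps^{-1})$ and $a=(a_0,a_1)$. The element $a$ translates a geodesic line through $x$. Let $d^+$ and $d^-$ be the directions at $x$ pointing to $ax$ and $a^{-1}x$. Each makes an angle $\pi/4$ with both factors, and its component in $X_\eps$ is the midpoint of an edge of the link. All directions at $x$ with these two properties lie in one $(H_0\times H_1)$-orbit.

We call the directions in this orbit \emph{diagonal}. A \emph{diagonal segment} is an $(H_0\times H_1)$-translate of $[x,a^nx]$ for some $n\ge1$. We use the same words for their images in $M$. The direction of a segment at either endpoint is the one pointing into the segment.

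\begin{lem}\label{lem:mixing}
Let $d$ and $d'$ be diagonal directions at points $y$ and $y'$ of $X$, and let $\Gamma'\le\Gamma$ have finite index. There are arbitrarily long diagonal segments $[y,\gamma y']$, with $\gamma\in\Gamma'$, whose directions at the endpoints are $d$ and $\gamma d'$.
\end{lem}

\begin{proof}
Write $d=gd^+$ and $d'=g'd^-$ with $g,g'\in H_0\times H_1$. The stabilizers $I^\pm$ of $d^\pm$ are open subgroups. Since $\Gamma'$ is dense in both factors, each factor acts ergodically on $\Gamma'\backslash(H_0\times H_1)$. By the Howe--Moore theorem \cite{HM}, right translation by $a$ is mixing on this space.

Hence $\Gamma'gI^+a^n$ meets $\Gamma'g'I^-$ for all large $n$. This gives $h\in gI^+$ and $\gamma\in\Gamma'$ with $ha^n\in\gamma g'I^-$. The segment $h[x,a^nx]$ is as required.
\end{proof}

\begin{proposition}\label{prop:loops}
In $M$ there are diagonal loops $\gamma_{i,j}$ based at $o$, for $1\le i\le k$ and $j\in\{1,2\}$, and a diagonal segment $\alpha$ from $o$ to $o'$, such that:
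\begin{itemize}
\item the $4k$ directions at the endpoints of the loops and the initial direction of $\alpha$ are pairwise at angle $\pi$;
\item for each $i$, the subgroup $F_i\le\Gamma$ generated by $\gamma_{i,1}$ and $\gamma_{i,2}$ is Zariski dense in $\mathbf G$, and contains an element which is regular in both $H_0$ and $H_1$.
\end{itemize}
\end{proposition}

\begin{proof}
The points of a smooth conic over $\F_{p_\eps}$, each with its tangent line, form $p_\eps+1\ge4k+1$ pairwise opposite flags. Midpoints of opposite flags are at distance $\pi$ in the link. Pairing flags from the two factors gives $4k+1$ diagonal directions at $x$ which are pairwise at angle $\pi$.

Lemma \ref{lem:mixing} gives $\alpha$ and the loops with these prescribed directions. We can also prescribe the image of each loop in $\SL_3(\F_5)$. To do so, take for $\Gamma'$ the kernel of reduction modulo $5$, and take $y=x$ and $y'=\gamma_0x$, where $\gamma_0\in\Gamma$ has the desired image. The group $\SL_3(\F_5)$ is generated by two elements, so we may arrange that each $F_i$ maps onto it.

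The loop $\gamma_{i,1}$ is a closed local geodesic. The corresponding element $f\in\Gamma$ therefore translates a line through $x$ with a diagonal direction. Projecting to $X_\eps$, we see that for some $n\ge1$,
$$f^l\in\SL_3(\Z_{p_\eps})\,a_\eps^{nl}\,\SL_3(\Z_{p_\eps})\qquad\text{for all }l\ge1.$$
By the spectral radius formula for $f$ and $f^{-1}$, the eigenvalues of $f$ in $H_\eps$ have absolute values $p_\eps^n$, $1$ and $p_\eps^{-n}$. So $f$ is regular, and $F_i$ is infinite.

Finally, $\SL_3(\F_5)$ acts irreducibly on $\mathfrak{sl}_3(\F_5)$, so $F_i$ acts irreducibly on $\mathfrak{sl}_3(\Q_5)$. The Lie algebra of the Zariski closure of $F_i$ is nonzero and $F_i$-invariant, hence is the whole Lie algebra. Thus $F_i$ is Zariski dense in $\mathbf G$.
\end{proof}

\section{A nonpositively curved complex of rank one}\label{sec:complex}

Let $Z$ be as in Theorem \ref{thm:main}. Choose a vertex $z_0$ and nonconstant locally geodesic loops $z_1,\dots,z_r$ based at $z_0$ which generate $\pi_1(Z,z_0)$. These loops may have a corner at their base point, and $r=0$ is allowed. We apply Section \ref{sec:buildings} with
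$$k=16r+21.$$
For instance, if $Z$ is a point we can take $k=21$, $p_0=89$ and $p_1=97$.

\subsection{Links and gluings}

A finite piecewise Euclidean complex is nonpositively curved if and only if its links are CAT(1) \cite[Theorem II.5.2]{BH}. Gluing two such complexes along isometric locally convex subcomplexes preserves nonpositive curvature, and both pieces remain locally convex \cite[Chapter II.11]{BH}. All attaching maps below follow finitely many straight segments, so they become cellular after subdivision.

Distances in links are measured in the path metric. They may exceed $\pi$, and they are infinite between different components.

\begin{lem}\label{lem:arcs}
Let $\Lambda$ be a finite piecewise spherical CAT(1) complex. Let $\Lambda'$ be obtained from it by attaching finitely many arcs along their endpoints. If every embedded circle of $\Lambda'$ which is not contained in $\Lambda$ has length at least $2\pi$, then $\Lambda'$ is CAT(1).

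This applies when each arc has length $\pi$ and joins two points at distance at least $\pi$ in $\Lambda$.
\end{lem}

\begin{proof}
The space $\Lambda'$ is compact and locally CAT(1). If it were not CAT(1), it would contain an isometrically embedded circle of length less than $2\pi$ \cite[Proposition II.4.16]{BH}. This circle would be a closed local geodesic of $\Lambda$, which is impossible.

In the special case, an embedded circle which leaves $\Lambda$ contains either two new arcs, or one new arc and a path of $\Lambda$ between its endpoints.
\end{proof}

\subsection{The construction}

\textbf{Step 1: a chain of copies of $M$.} Let $M_1,\dots,M_k$ be copies of $M$, and let $\eps(i)\in\{0,1\}$ be the parity of $i$. For $1\le i<k$, glue $M_{i+1}$ to $M_i$ by the identity of $N_{\eps(i)}$. Call the result $Y_1$.

The complex $Y_1$ is nonpositively curved, and each $M_i$ is locally convex in it. By van Kampen's theorem, $\pi_1(Y_1,o)$ is generated by the groups $\pi_1(M_i,o)$. Since $S\subset N_0\cap N_1$, all the copies of $o$ are identified, and so are all the copies of $o'$. The folding map $Y_1\to M$, which is the identity on each copy, does not increase distances, either in the space or in its links.\\

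\textbf{Step 2: a cylinder, and the complex $Z$.} Let $R$ be a metric rose with $2k$ petals, indexed by the pairs $(i,j)$, where the petal $(i,j)$ has the length of $\gamma_{i,j}$. Define two maps $\varphi,\varphi':R\to Y_1$. The map $\varphi$ sends the petal $(i,j)$ to the copy of $\gamma_{i,j}$ in $M_i$. The map $\varphi'$ sends it to the copy in $M_1$.

After folding, both maps become the same map $R\to M$, which is a local isometry by Proposition \ref{prop:loops}. Hence $\varphi$ and $\varphi'$ are local isometries. Attach $R\times[0,1]$ to $Y_1$ by $\varphi$ on $R\times\{0\}$ and by $\varphi'$ on $R\times\{1\}$. This preserves nonpositive curvature \cite[Proposition II.11.13]{BH}. Then join $o$ to $z_0\in Z$ by an edge $e$. The resulting complex $Y_2$ is nonpositively curved, and $Y_1$ and $Z$ are locally convex in it.

Let $t$ be the loop at $o$ which crosses the cylinder above the vertex of $R$, from $0$ to $1$. Put
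$$c_0=t,\qquad c_j=e\,z_j\,e^{-1}\quad(1\le j\le r).$$
The group $\pi_1(Y_2,o)$ is generated by $\pi_1(Y_1,o)$ and $c_0,\dots,c_r$. For $0\le l\le4r+5$, let $\alpha_l$ be the copy of $\alpha$ in $M_{4l+1}$.

\begin{lem}\label{lem:side}
For $0\le j\le r$, the path $\hat c_j=\alpha_{4j}^{-1}\,c_j\,\alpha_{4j+1}$ from $o'$ to $o'$ is a local geodesic of $Y_2$.
\end{lem}

\begin{proof}
Only the junctions need to be checked. The directions of $e$ are isolated points of the links at $o$ and $z_0$, which settles the case $j\ge1$.

Consider a direction of $t$ at $o$. In the link of $o$, it is joined to the link in $Y_1$ by $4k$ legs of length $\pi/2$, which end at directions of petals. By folding, each of these endpoints is at distance at least $\pi$ from the initial direction of $\alpha_l$ in the link in $Y_1$. The same holds in $Y_2$, because $Y_1$ is locally convex. Every path from the direction of $t$ to that of $\alpha_l$ passes through one of these endpoints, so it has length at least $\pi$.
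\end{proof}

\textbf{Step 3: triangles.} By Lemma \ref{lem:mixing}, there is a diagonal loop $\beta$ in $M$, based at $o'$, which is longer than every $\hat c_j$. Let $\beta_l$ be its copy in $M_{4l+1}$. For $0\le j\le r$, attach to $Y_2$ an isosceles Euclidean triangle whose three sides follow, at unit speed, the paths
$$\hat c_j,\qquad\beta_{4j+2},\qquad\beta_{4j+3}.$$
Call the result $W$, and put $G=\pi_1(W,o)$. The complex $W$ is finite, connected, and of dimension $\max(4,\dim Z)$.

The purpose of the triangles is to make the generators $c_j$ redundant. Adding relators of this kind is standard in small cancellation theory, see \cite{MO}, and \cite{Wi} for a metric version of a related construction.

\subsection{Curvature and rank}

\begin{proposition}\label{prop:geometry}
The complex $W$ is nonpositively curved, $Z$ is locally convex in $W$, and $G$ contains a rank one isometry of the universal cover.
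\end{proposition}

\begin{proof}
Let $y\in Y_2$. Each passage through $y$ of the interior of a side of a triangle adds an arc of length $\pi$ to the link of $y$. The sides are local geodesics, so the endpoints of this arc are at distance at least $\pi$. By Lemma \ref{lem:arcs}, adding all these arcs leaves the link CAT(1). It also creates no shortcut of length less than $\pi$ between old directions. If $y\ne o'$, nothing else is added to the link.

It remains to study the link $\Lambda$ of $o'$ in $W$. It is obtained from a CAT(1) complex $\Lambda_0$ by attaching one \emph{corner arc} for each corner of a triangle. Here $\Lambda_0$ consists of the link of $o'$ in $Y_1$, together with arcs of length $\pi$ coming from the cylinder and from the sides of the triangles. Each of these arcs joins the two directions of a diagonal segment passing through $o'$ inside a single $M_i$.

We define a height function $h:\Lambda_0\to\mathbb R$. The link of $o'$ in $M_i$ is the join of its links in $N_{\eps(i-1)}$ and $N_{\eps(i)}$. At a point of this join at angle $\theta\in[0,\pi/2]$ from the first factor, put
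$$h=(i-1)\frac\pi2+\theta.$$
The second factor of the $i$-th join is the first factor of the next one, and there are no other identifications. So $h$ is well defined on the link in $Y_1$. The two endpoints of each added arc have $\theta=\pi/4$ in the same join, and we extend $h$ to be constant on the arc. Then $h$ is $1$-Lipschitz on $\Lambda_0$.

The directions of $\alpha_l$ and $\beta_l$ at $o'$ lie in
$$B_l=h^{-1}(2\pi l+\pi/4).$$
Distinct sets $B_l$ are at distance at least $2\pi$ in $\Lambda_0$. The corner arcs of the $j$-th triangle join $B_{4j+1}$ to $B_{4j+2}$, then $B_{4j+2}$ to $B_{4j+3}$, and then $B_{4j+3}$ to $B_{4j}$. Thus the graph with one vertex for each $B_l$ and one edge for each corner arc is a forest.

An embedded circle of $\Lambda$ which is not contained in $\Lambda_0$ consists of distinct corner arcs, joined by possibly constant paths in $\Lambda_0$. A forest has no closed walk without repeated edges. So one of these paths joins two distinct sets $B_l$, and the circle has length at least $2\pi$. By Lemma \ref{lem:arcs}, $\Lambda$ is CAT(1). Hence $W$ is nonpositively curved.

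Since $o'\notin Z$, the triangles create no shortcut of length less than $\pi$ in the link of a point of $Z$. So $Z$ is locally convex in $W$.

Finally, consider the closed path $\beta_{4r+4}\beta_{4r+5}$. The sets $B_{4r+4}$ and $B_{4r+5}$ are at distance at least $2\pi$ from all corner arcs, and hence also from each other in $\Lambda$. Therefore both halves of the path remain local geodesics in $W$, and at each of the two junctions the two directions are at distance at least $2\pi$. The path is a closed local geodesic, and it lifts to an axis of an element of $G$. If this axis bounded a flat half-plane, the two directions at a junction would be joined by a path of length $\pi$ in $\Lambda$. So the element has rank one.
\end{proof}

\subsection{Relations in the group $G$}

For $1\le i\le k$, let $\iota_i:\Gamma\to G$ be induced by the inclusion of $M_i$. Put $\iota_0(\gamma)=t\,\iota_1(\gamma)\,t^{-1}$. The next proposition is all that we shall use about $G$.

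\begin{proposition}\label{prop:relations}
The homomorphisms $\iota_0,\dots,\iota_k$ have the following properties.
\begin{enumerate}
\item The subgroups $\iota_1(\Gamma),\dots,\iota_k(\Gamma)$ generate $G$.
\item For $1\le i<k$, the maps $\iota_i$ and $\iota_{i+1}$ agree on $K_{\eps(i)}$.
\item For $1\le i\le k$, the maps $\iota_i$ and $\iota_0$ agree on $F_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
The $j$-th triangle shows that $c_j$ is homotopic in $W$, relative to $o$, to a loop of $Y_1$. This gives (1). The gluing along $N_{\eps(i)}$ gives (2), and the cylinder gives (3).
\end{proof}

\section{The case of unitary representations}\label{sec:unitary}

We first explain why these relations force Property $(T)$. This section is not needed for the general proof, which follows the same plan.

Consider a unitary representation of $\Gamma$ and an $F_i$-invariant vector $v$. View $\Gamma$ as a dense subgroup of $H_1$. Take the vectors which are fixed by the intersection of $\Gamma$ with some open subgroup of $H_1$. Their closure is $\Gamma$-invariant, contains the $K_0$-invariant vectors, and carries a continuous representation of $H_1$ extending that of $\Gamma$. The orthogonal projection of $v$ to this subspace is fixed by $F_i$, which is unbounded in $H_1$. By the Howe--Moore theorem, it is fixed by all of $H_1$. The same argument applies to $H_0$. Therefore
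\begin{equation}\label{eq:unitary}
P_{K_0}v=P_\Gamma v=P_{K_1}v.
\end{equation}

Now take a unitary representation of $G$, and let $Q_i$ be the orthogonal projection onto the $\iota_i(\Gamma)$-invariant vectors. A vector $v$ in the range of $Q_0$ is fixed by every $\iota_i(F_i)$. Consecutive copies of $\Gamma$ share $K_0$ or $K_1$, so \eqref{eq:unitary} gives
$$Q_1v=Q_2v=\dots=Q_kv.$$
This vector is $G$-invariant. Since $\Gamma$ has Property $(T)$, the operator $Q_1Q_0$ moves an almost invariant unit vector only slightly, and so sends it to a nonzero invariant vector.

\section{The group $G$ has strong Banach Property $(T)$}\label{sec:proof}

In Subsections \ref{sub:smooth} to \ref{sub:mautner} we prove Theorem \ref{thm:mautner}. The notation there is independent of Sections \ref{sec:buildings} and \ref{sec:complex}. We write $H=\SL_3(\Q_p)$, and $\Gamma$, $K$, $F$, $\cE$ are as in the theorem. We let $\pi$ be an $(s,L)$-bounded representation of $\Gamma$ on $E\in\cE$, and $\eta\in E^*$ an $F$-invariant functional. The number $s$ will be fixed in Subsection \ref{sub:letters}.

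\subsection{Smooth vectors}\label{sub:smooth}

Give $M_3(\Q_p)$ the norm $\|T\|=\max|T_{ab}|_p$, which is ultrametric and submultiplicative. For $j\ge0$, put
$$U_j=\{u\in H:\|u-1\|\le p^{-j}\},\qquad U=U_0=\SL_3(\Z_p).$$
Let $E_j$ be the space of vectors fixed by $\Gamma\cap U_j$, and let $E_\infty=\bigcup_jE_j$.

For $v\in E_j$ and $h\in H$, define $\pi(h)v=\pi(\gamma)v$, where $\gamma$ is any element of $\Gamma\cap hU_j$. Since $\Gamma$ is dense, this extends the action of $\Gamma$ on $E_\infty$ to a representation of $H$ in which every vector has an open stabilizer. The group $U$ acts on $E_j$ through the finite group $U/U_j$. Moreover,
\begin{equation}\label{eq:level}
\|h\|\,\|h^{-1}\|\le p^b\quad\Longrightarrow\quad hU_{j+b}h^{-1}\subset U_j\ \text{ and }\ \pi(h)E_j\subset E_{j+b}.
\end{equation}

The action of $U$ on $E_\infty$ need not be bounded. The next lemma controls it on each $E_j$.

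\begin{lem}\label{lem:compact}
There is $\kappa$, depending only on $\Gamma$, such that $\|\pi(u)v\|\le Le^{s\kappa j}\|v\|$ for all $u\in U$, $j\ge1$ and $v\in E_j$.
\end{lem}

\begin{proof}
The group $K$ has Property $(T)$. So it is finitely generated, and the Cayley graphs of its finite quotients, for a fixed generating set, have a uniform expansion constant \cite{BHV}. Their diameter is therefore at most a constant times the logarithm of their order. The quotient $K/(K\cap U_j)=U/U_j$ has order at most $p^{9j}$. Hence every coset $uU_j$ contains an element of $K$ whose word length in $\Gamma$ is at most $\kappa j$.
\end{proof}

\subsection{A family of words in $F$}\label{sub:letters}

Let $m$ be given by Lemma \ref{lem:fourier}. For $h\in H$, let $A_h$ be the operator $T\mapsto h^{-1}Th$ on $M_3(\Q_p)$. Thus $A_{hh'}=A_{h'}A_h$.

Fix a regular element $f\in F$. It is diagonalizable over $\Q_p$. The operator $A_f$ has a unique eigenvalue $\lambda$ of largest absolute value. This eigenvalue is simple, and $|\lambda|_p\ge p$. It has an eigenvector $V$ with $V^2=0$ and $\|V\|=1$. For a linear form $\ell'$, write $\ell'\otimes V$ for the operator $T\mapsto\ell'(T)V$. There is a linear form $\ell$ with $\ell(V)=1$ such that
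\begin{equation}\label{eq:proximal}
\omega_d:=\|\lambda^{-d}A_f^d-\ell\otimes V\|\longrightarrow0\qquad(d\to\infty).
\end{equation}

The condition $\ell(A_hV)\ne0$ defines a nonempty Zariski open subset of $\SL_3$. The adjoint representation is irreducible. So for fixed $g$, the elements $h$ such that $\ell\circ A_h$ and $\ell\circ A_g$ are proportional on $\mathfrak{sl}_3$ form a proper Zariski closed subset. Since $F$ is Zariski dense, we can choose $g_1,\dots,g_m\in F$ such that the forms
$$\ell_i=\frac{\ell\circ A_{g_i}}{\ell(A_{g_i}V)}$$
are defined and have pairwise distinct restrictions to $\mathfrak{sl}_3$. They satisfy $\ell_i(V)=1$.

Matrices of square zero span $\mathfrak{sl}_3$. We may therefore fix a power $D\ge1$ of $p$ such that:
\begin{itemize}
\item $\|\ell\|\le D$ and $\|\ell_i\|\le D$ for all $i$;
\item whenever $i\ne i'$, there is a matrix $V'$ with $V'^2=0$, $\|V'\|=1$ and $|\ell_i(V')-\ell_{i'}(V')|_p>D^{-1}$.
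\end{itemize}

The next lemma produces words whose action is essentially determined by their first letter.

\begin{lem}\label{lem:letters}
There are $y_1,\dots,y_m\in F$ and $\mu\in\Q_p$, with $|\mu|_p\ge1$, such that every word $w=y_{i_1}\cdots y_{i_r}$ with $r\ge1$ satisfies
$$\|\mu^{-r}A_w-\ell_{i_1}\otimes V\|\le D^{-2}.$$
\end{lem}

\begin{proof}
For a large integer $d$, and with indices modulo $m$, put
$$y_i=(g_if^d)(g_{i+1}f^d)\cdots(g_{i+m-1}f^d),\qquad\mu=\lambda^{md}\prod_{i=1}^m\ell(A_{g_i}V).$$
We have $(\ell_{i'}\otimes V)(\ell_i\otimes V)=\ell_i\otimes V$. So by \eqref{eq:proximal}, $\mu^{-1}A_{y_i}$ tends to $\ell_i\otimes V$ as $d\to\infty$. Fix $d$ so that $|\mu|_p\ge1$ and
$$\mu^{-1}A_{y_i}=\ell_i\otimes V+S_i,\qquad\|S_i\|\le D^{-4}.$$

We prove by induction on $r$ that $\mu^{-r}A_w=\ell'\otimes V+R$, where $\|\ell'-\ell_{i_1}\|\le D^{-2}$ and $\|R\|\le D^{-3}$. This holds for $r=1$. If it holds for $w$, then $\|\mu^{-r}A_w\|\le D$, and
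$$\mu^{-r-1}A_{wy_i}=(\ell'+\ell_i\circ R)\otimes V+S_i\,\mu^{-r}A_w.$$
Here $\|\ell_i\circ R\|\le D^{-2}$ and $\|S_i\,\mu^{-r}A_w\|\le D^{-3}$. The ultrametric inequality completes the induction and gives the lemma.
\end{proof}

Choose an integer $b\ge1$ such that $\|y\|\,\|y^{-1}\|\le p^b$ and $|y|\le b$ for every $y\in\{f,y_1,\dots,y_m\}$. We now fix $s>0$ with
\begin{equation}\label{eq:s}
s\,b(1+2b)(1+2\kappa)<\log2.
\end{equation}
This number depends only on $\Gamma$, $F$ and $\cE$.

\subsection{Vanishing on eigenvectors of a root group}

For $\tau\in\Q_p$, put $\nu(\tau)=1+\tau V$. This is a one-parameter subgroup of $H$. Recall that the kernel of a nontrivial continuous character of $\Q_p$ is a ball $\{|\tau|_p\le\delta\}$, with $\delta\in p^{\Z}$.

\begin{proposition}\label{prop:vanishing}
Let $\chi$ be a continuous character of $\Q_p$ with kernel $\{|\tau|_p\le\delta\}$, where $\delta\in p^{\Z}$. Let $\zeta\in E_\infty$ satisfy
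$$\pi(\nu(\tau))\zeta=\chi(\tau)\zeta\qquad\text{whenever }|\tau|_p\le\delta D^2.$$
Then $\eta(\zeta)=0$.
\end{proposition}

\begin{proof}
We may assume $\zeta\ne0$. Choose $j_0\ge1$ with $\zeta\in E_{j_0}$. Let $n$ be a large integer, and put $d=2bn$. For $1\le r\le n$, define the integer $j_r$ by
$$p^{-j_r}\,|\mu^r\lambda^d|_p=\delta D.$$
Since $|\mu|_p\ge1$ and $|\lambda|_p\ge p$, we have $j_r\ge d-\log_p(\delta D)\ge bn$ for large $n$.\\

\emph{Translates of $\zeta$ are eigenvectors.} Let $w$ be a word of length $r$ in $y_1,\dots,y_m$, beginning with $y_i$. Let $u=1+T\in U_{j_r}$. Lemma \ref{lem:letters} gives $\|A_wT\|\le D|\mu|_p^r\,p^{-j_r}$. By \eqref{eq:proximal},
$$(wf^d)^{-1}u\,(wf^d)=1+\tau V+R,\qquad\tau=\lambda^d\ell(A_wT),\qquad\|R\|\le\omega_d\,\delta D^2.$$
By Lemma \ref{lem:letters} again, and since $\|\ell\|$ and $\|\ell_i\|$ are at most $D$,
$$|\tau-\mu^r\lambda^d\ell_i(T)|_p\le\delta,\qquad|\mu^r\lambda^d\ell_i(T)|_p\le\delta D^2.$$
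In particular $|\tau|_p\le\delta D^2$. The element
$$\nu(-\tau)\,(wf^d)^{-1}u\,(wf^d)=1+(1-\tau V)R$$
of $H$ tends to $1$ as $n\to\infty$, uniformly in $r$, $w$ and $u$. For large $n$ it lies in $U_{j_0}$, and so it fixes $\zeta$. Consequently
\begin{equation}\label{eq:eigen}
\pi(u)\pi(wf^d)\zeta=\psi_{r,i}(u)\,\pi(wf^d)\zeta,\qquad\text{where }\psi_{r,i}(u)=\chi\big(\mu^r\lambda^d\ell_i(u-1)\big).
\end{equation}
As $\zeta\ne0$, this shows that $\psi_{r,i}$ is a character of $U_{j_r}$. It depends on $w$ only through its length and its first letter.

For fixed $r$, these $m$ characters are distinct. Indeed, given $i\ne i'$, take $V'$ as in the definition of $D$, and put $u=1+p^{j_r}V'\in U_{j_r}$. Then $|\mu^r\lambda^d(\ell_i-\ell_{i'})(u-1)|_p>\delta$, so $\psi_{r,i}(u)\ne\psi_{r,i'}(u)$.\\

\emph{An invariant norm.} Put $J=j_0+b(n+d)$. By \eqref{eq:level}, the vector $\pi(wf^d)\zeta$ lies in $E_J$ for every word $w$ of length $n$. On $E_J$, consider the $U$-invariant norm
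$$\|v\|_*=\Big(\frac1{|U/U_J|}\sum_{u\in U/U_J}\|\pi(u)v\|^2\Big)^{1/2}.$$
With this norm, $E_J$ is isometric to a subspace of a finite $\ell^2$-sum of copies of $E$. Lemma \ref{lem:compact}, applied to $u$ and $u^{-1}$, gives
\begin{equation}\label{eq:norms}
\Theta^{-1}\|v\|\le\|v\|_*\le\Theta\|v\|,\qquad\Theta=Le^{s\kappa J}.
\end{equation}

\emph{Averaging one letter at a time.} For a word $w'$ of length $n-r$, where $0\le r\le n$, put
$$\zeta_{w'}=m^{-r}\sum_{w}\pi(w'wf^d)\zeta,$$
the sum being over the $m^r$ words $w$ of length $r$. If $r\ge1$, then $\zeta_{w'}=\frac1m\sum_i\zeta_{w'y_i}$.

Since $j_r\ge bn$, the group $w'U_{j_r}w'^{-1}$ is contained in $U$, by \eqref{eq:level}. So it acts on $(E_J,\|\cdot\|_*)$ by isometries, through a finite quotient. By \eqref{eq:eigen}, for $u\in U_{j_r}$ the element $w'uw'^{-1}$ multiplies $\zeta_{w'y_i}$ by $\psi_{r,i}(u)$. Lemma \ref{lem:fourier} now gives
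$$\|\zeta_{w'}\|_*\le\frac12\max_i\|\zeta_{w'y_i}\|_*.$$
We apply this $n$ times, starting from the empty word, and then use \eqref{eq:norms}. We obtain
$$\|\zeta_\emptyset\|\le2^{-n}\,\Theta^2\max_{w}\|\pi(wf^d)\zeta\|\le2^{-n}\,\Theta^2Le^{sb(n+d)}\|\zeta\|,$$
where $w$ ranges over the words of length $n$.

All the elements $wf^d$ lie in $F$, so $\eta(\zeta_\emptyset)=\eta(\zeta)$. Since $n+d=(1+2b)n$, we conclude that
$$|\eta(\zeta)|\le L^3e^{2s\kappa j_0}\,\|\eta\|\,\|\zeta\|\,\Big(\frac12\,e^{s\,b(1+2b)(1+2\kappa)}\Big)^n.$$
By \eqref{eq:s}, the right-hand side tends to $0$ as $n\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mautner}}\label{sub:mautner}

Let
$$H_\eta=\{h\in H:\eta(\pi(h)v)=\eta(v)\text{ for all }v\in E_\infty\}.$$
This is a subgroup of $H$ which contains $F$. Since $K$-invariant vectors lie in $E_\infty$, it is enough to prove that $H_\eta=H$.

We first show that $\nu(\Q_p)\subset H_\eta$. Let $v\in E_\infty$, and let $B\subset\Q_p$ be a ball centred at $0$. The stabilizer of $v$ is open, so $v$ is a finite sum of eigenvectors of the compact abelian group $\nu(B)$.

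Consider one of these eigenvectors whose character is nontrivial, with kernel $\{|\tau|_p\le\delta\}\subsetneq B$. Decompose it further under $\nu(B')$, where $B'\supset B$ is a ball of radius at least $\delta D^2$. Each resulting character of $B'$ extends to $\Q_p$. The kernel of the extension is a ball whose intersection with $B$ is $\{|\tau|_p\le\delta\}$, so it equals $\{|\tau|_p\le\delta\}$. By Proposition \ref{prop:vanishing}, $\eta$ vanishes on each piece.

Thus $\eta$ vanishes on all the components of $v$ with a nontrivial character of $B$. It follows that $\eta(\pi(\nu(\tau))v)=\eta(v)$ for $\tau\in B$. As $B$ is arbitrary, $\nu(\Q_p)\subset H_\eta$.

By Zariski density, the $F$-conjugates of $V$ span $\mathfrak{sl}_3(\Q_p)$. Choose a basis $V_1,\dots,V_8$ among them. The group $H_\eta$ contains all the products $(1+\tau_1V_1)\cdots(1+\tau_8V_8)$. By the inverse function theorem, $H_\eta$ is open.

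Finally, consider the six root groups of $H$ in a basis which diagonalizes $f$. Each of them is contracted to the identity by conjugation by $f$ or by $f^{-1}$. Since $H_\eta$ is open and contains $f$, it contains all six. They generate $H$, so $H_\eta=H$.\qed

\subsection{Conclusion of the proof}

We return to the notation of Sections \ref{sec:buildings} and \ref{sec:complex}. Fix a class $\cE$ of nontrivial type. The following statement replaces \eqref{eq:unitary}.

\begin{corollary}\label{cor:projections}
There is $s_0>0$ such that the following holds for every $L$, every $(s_0,L)$-bounded representation $\pi$ of $\Gamma$ on a space $E\in\cE$, every $i$ and every $\eps$.
\begin{itemize}
\item If $\eta\in E^*$ is $F_i$-invariant, then $\eta\circ P_{K_\eps}=\eta\circ P_\Gamma$.
\item If $v\in E$ is $F_i$-invariant, then $P_{K_\eps}v=P_\Gamma v$.
\end{itemize}
\end{corollary}

\begin{proof}
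View $\Gamma$ as a dense subgroup of $H_{1-\eps}$. Then $K_\eps=\Gamma\cap\SL_3(\Z_{p_{1-\eps}})$, and this group has Property $(T)$. By Proposition \ref{prop:loops}, Theorem \ref{thm:mautner} applies with $F=F_i$. Choose $s_0$ small enough for these finitely many applications, both to $\cE$ and to the class of duals. Choose it also small enough for Theorem \ref{thm:lattices} to provide $P_\Gamma$, $P_{K_0}$ and $P_{K_1}$.

Theorem \ref{thm:mautner} gives $\eta\circ\pi(\gamma)P_{K_\eps}=\eta\circ P_{K_\eps}$ for all $\gamma\in\Gamma$. Averaging over $\gamma$ and passing to the limit gives $\eta\circ P_\Gamma P_{K_\eps}=\eta\circ P_{K_\eps}$. Since $P_\Gamma P_{K_\eps}=P_\Gamma$, the first point follows.

For the second point, let $\vartheta\in E^*$. We apply Theorem \ref{thm:mautner} to the dual representation, with the $K_\eps$-invariant vector $\vartheta\circ P_{K_\eps}$ and the $F_i$-invariant functional given by evaluation at $v$. As $\vartheta$ is arbitrary, we obtain $P_{K_\eps}\pi(\gamma)v=P_{K_\eps}v$ for all $\gamma\in\Gamma$. Averaging gives $P_\Gamma v=P_{K_\eps}P_\Gamma v=P_{K_\eps}v$.
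\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:geometry}, it remains to prove that $G$ has strong Property $(T)$ with respect to $\cE$.

Choose $C$ such that $|\iota_i(\gamma)|\le C|\gamma|$ for all $\gamma\in\Gamma$ and $0\le i\le k$. Let $\pi$ be an $(s_0/C,L)$-bounded representation of $G$ on $E\in\cE$. Each representation $\pi\circ\iota_i$ of $\Gamma$ is $(s_0,L)$-bounded. Let $Q_i$ be its projection $P_\Gamma$, and let $Q_{i,\eps}$ be its projection $P_{K_\eps}$.

Let $1\le i\le k$. By Proposition \ref{prop:relations}(3), the vectors $Q_0v$ and the functionals $\vartheta\circ Q_0$ are invariant under $\iota_i(F_i)$. Corollary \ref{cor:projections} therefore gives
$$Q_{i,\eps}Q_0=Q_iQ_0,\qquad Q_0Q_{i,\eps}=Q_0Q_i\qquad(\eps=0,1).$$
By Proposition \ref{prop:relations}(2), we have $Q_{i,\eps(i)}=Q_{i+1,\eps(i)}$ for $1\le i<k$. Hence
$$Q_1Q_0=Q_2Q_0=\dots=Q_kQ_0,\qquad Q_0Q_1=Q_0Q_2=\dots=Q_0Q_k.$$

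Put $P=Q_1Q_0Q_1$. The identities above show that $P=Q_iQ_0Q_i$ for $1\le i\le k$. So $\pi(g)P=P\pi(g)=P$ for every $g\in\iota_i(\Gamma)$. By Proposition \ref{prop:relations}(1), this holds for every $g\in G$.

Let $m_n$ be the measures on $\Gamma$ given by Theorem \ref{thm:lattices}. The measures
$$m'_n=\iota_1(m_n)*\iota_0(m_n)*\iota_1(m_n)$$
are finitely supported probability measures on $G$, independent of $\pi$ and $L$. For fixed $L$, each of the three factors of $\pi(m'_n)$ converges uniformly in $\pi$, and is therefore uniformly bounded. Thus $\pi(m'_n)$ converges to $P$ uniformly in $\pi$, as required by Definition \ref{def:T}.
\end{proof}

\end{document}
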